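\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HYP}{\mathrm{HYP}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\PCA}{\Pi^1_1\text{-}\mathsf{CA}_0}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\restricts}{\mathop{\upharpoonright}}

\begin{document}

\title{Hyperdegrees with no minimal upper bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every countable set of Turing degrees has a minimal upper bound. Sacks asked whether the same is true of hyperdegrees. We show that it is not: there is an ascending sequence of hyperdegrees below Kleene's $\cO$ with no minimal upper bound. The proof arranges that every upper bound encodes all terms of the sequence in a single real, part of which can be discarded. We also construct a countable $\beta$-model of $\PCA$ whose hyperdegrees have no minimal upper bound.
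\end{abstract}

\maketitle

\section{Introduction}

A basic question about any notion of reducibility is how economically a countable family of reals can be encoded in one real. For Turing reducibility the answer is classical. A strictly ascending sequence of degrees never has a least upper bound \cite{Spector}, but every countable set of degrees has a minimal one \cite{Sacks63}. Hyperarithmetic reducibility $\le_h$ is harder to analyze, because the reductions available to a real $x$ depend on the ordinal $\omega_1^x$, which may go up when we pass to an upper bound.

\begin{definition}
A real $x$ is an \emph{upper bound} of a set $A$ of reals if $a\le_h x$ for all $a\in A$. It is a \emph{minimal upper bound} if, in addition, no $y<_h x$ is an upper bound of $A$.
\end{definition}

Gandy and Sacks \cite{GandySacks} constructed a minimal hyperdegree by forcing with perfect trees. Sacks \cite{Sacks76} extended the method to obtain a minimal upper bound for the reals of any countable, locally countable admissible set satisfying $\Sigma_1$ dependent choice. He asked whether every countable set of hyperdegrees has a minimal upper bound. The closest earlier result that we know is due to Abramson \cite{Abramson}, who found a countable admissible set over which Sacks's forcing produces non-minimal upper bounds. That result limits the method, but does not exclude minimal upper bounds obtained in other ways. To our knowledge the question has remained open. We answer it negatively:

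\begin{theorem}\label{thm:main}
For every real $r$ there are reals $r\le_T a_0\le_T a_1\le_T\cdots$ such that $a_0<_h a_1<_h\cdots<_h\cO^r$ and $\{a_n\mid n<\omega\}$ has no minimal upper bound. In fact, for every upper bound $x$ there is $y<_h x$ such that $a_n\le_T y$ for all $n$.
\end{theorem}

We then show that a counterexample can be closed under the hyperjump. Recall that a \emph{$\beta$-model} is an $\omega$-model that is correct about $\Sigma^1_1$ statements with parameters.

\begin{theorem}\label{thm:beta}
There is a countable $\beta$-model of $\PCA$ with no minimal upper bound.
\end{theorem}

A related idea appears in the work of Jeon, Lutz, Pakhomov and Walsh \cite{JLPW}, who rank theories by what their $\beta$-models are obliged to encode. To get above countably many theories at once, they pack countably many models into one real, and use forcing to find a theory all of whose transitive models contain that real \cite[\S5]{JLPW}. Our construction is loosely analogous, with the property of being an upper bound in place of a theory, and with $\HYP(x)=\{y\mid y\le_h x\}$ in place of a model.

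Two features are specific to our setting. First, a code for the family that belonged to $\HYP(x)$ for every upper bound $x$ would be a least upper bound. So the code must be determined only up to some surplus information. Second, the encoding relation between $\beta$-models is well-founded \cite{JLPW,LutzWalsh}, so it cannot supply an infinite descent through upper bounds. Our descent takes place among reals with a fixed value of $\omega_1^x$. We achieve both by indexing the code by a pseudo-well-order \cite{Harrison} and carrying out the forcing inside an ill-founded model.

The forcing is a variant of Steel's forcing with tagged trees \cite{Steel}, and Lemma \ref{lem:retag} is a version of his retagging lemma. Steel's forcing controls the generic branches of a tree, whereas we must control all branches. Harrington's solution of McLaughlin's conjecture \cite{Harrington} gives control of this kind by a priority argument, and suggested that it should be possible here. We obtain it by building certificates into the forcing conditions.

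\section{Preliminaries}\label{sec:prelim}

In this section, we collect the classical facts that we use. They can be found in \cite[Part A]{SacksHRT}. We write $\cO^x$ for the hyperjump of $x$, and $\omega_1^x$ for the least ordinal that is not recursive in $x$.

\begin{proposition}[Spector]\label{prop:spector}
If $x\le_h y$, then $\omega_1^x\le\omega_1^y$, and the inequality is strict if and only if $\cO^x\le_h y$. \qed
\end{proposition}

\begin{proposition}[Gandy]\label{prop:gandy}
Every non-empty $\Sigma^1_1(r)$ set of reals has an element $w\le_T\cO^r$ with $\omega_1^{r\oplus w}=\omega_1^r$. \qed
\end{proposition}

\begin{proposition}[Kleene, Spector]\label{prop:bounded}
If $P(n,z)$ is $\Pi^1_1(x)$, then so is $\exists z\le_h x\,P(n,z)$. The order types of the members of a $\Sigma^1_1(x)$ set of well-orders are bounded below $\omega_1^x$. \qed
\end{proposition}

\begin{proposition}[Feferman, Thomason]\label{prop:cohen}
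If a finite tuple $g$ of reals meets every dense set of Cohen conditions in $\HYP(\cO^x)$, then $\omega_1^{x\oplus g}=\omega_1^x$. \qed
\end{proposition}

Fix a real $r$ until the end of \S\ref{sec:exist}. We call $x$ \emph{low} if $r\le_h x$ and $\omega_1^x=\omega_1^r$. If $y\ge_T r$ is low, then every set in $\HYP(y)$ is many-one reducible to an iterate of the Turing jump of $y$ along an $r$-recursive well-order. We use this in the following form.

\begin{proposition}\label{prop:borel}
If $y\ge_T r$ is low and $u\in\HYP(y)$ is a subset of $\omega$, then there is an $r$-recursive sequence of codes for Borel sets $B_i$ such that $u=\{i\mid y\in B_i\}$. \qed
\end{proposition}

For a tree $U\subseteq\omega^{<\omega}$, let $\prec$ be the Kleene--Brouwer order: $\tau\prec\sigma$ if $\tau$ properly extends $\sigma$ or lies to the left of $\sigma$. Let $\tau^-$ be the parent of $\tau$, with $\varnothing^-=\varnothing$.

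\begin{definition}
A \emph{Harrison tree} is an ill-founded $r$-recursive tree $U\subseteq\omega^{<\omega}$ such that the well-founded part of $(U,\prec)$ has order type $\omega_1^r$. We denote this well-founded part by $W$, and the leftmost branch of $U$ by $b$.
\end{definition}

\begin{lemma}\label{lem:harrison}
Let $U$ be a Harrison tree, let $x$ be low, and let $X\subseteq U$ be $\Pi^1_1(x)$.
\begin{enumerate}
\item The initial segments of $b$ are coinitial in $U\setminus W$.
\item For each $\sigma\subset b$, the nodes $v\in W$ with $\sigma\subseteq v^-\subset b$ are cofinal in $W$.
\item If $X\supseteq U\setminus W$, then $X$ contains a non-empty final segment of $W$.
\item If $X\cap W=\varnothing$, then there is $\sigma\subset b$ such that $\sigma\prec\tau$ for all $\tau\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The initial segments of $b$ form a descending sequence, and a node that is not to the left of $b$ lies above almost all of them. An infinite descending sequence that began to the left of $b$ would converge to a branch to the left of $b$. So $W$ is the set of nodes to the left of $b$, and (1) follows.

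Every $\tau\in W$ extends a node $v=(b\restricts n)^\frown i$ with $i<b(n)$, and then $\tau\preceq v\in W$. Only finitely many such $v$ have $n<|\sigma|$, and $W$ has no largest element. This gives (2).

In (3), $U\setminus X$ is a $\Sigma^1_1(x)$ subset of $W$, so it is bounded in $W$ by Proposition \ref{prop:bounded}. In (4), the upward closure of $X$ is $\Pi^1_1(x)$ and disjoint from $W$. By (3) it omits an element of $U\setminus W$, and by (1) it omits some $\sigma\subset b$.
\end{proof}

Our codes will be arrays whose columns are indexed by a non-empty countable linear order $(D,\prec)$.

\begin{definition}
An \emph{array} over $C\subseteq D$ is a sequence $z$, of length at most $\omega$, of finitely supported functions $C\to\omega$. For $d\in C$, the \emph{column} $z_d$ is given by $z_d(i)=z(i)(d)$. We write $z^{\succeq v}$ and $z^{\succ v}$ for the restrictions of $z$ to the columns $d\succeq v$ and $d\succ v$.

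For $v\in D$, let $T_v$ be the tree of finite arrays over $\{d\mid d\succeq v\}$. We regard these countable trees as pairwise disjoint, and call the elements of $T=\bigcup_v T_v$ \emph{nodes}. For $S\subseteq T$, let $[S]_v$ be the set of infinite branches of $T_v$ all of whose initial segments are in $S$.
\end{definition}

When $D$ is a Harrison tree, we regard subsets of $T$ as reals, and we identify an infinite array $z$ with the set of triples $(d,i,z_d(i))$.

\section{Encoding systems have no minimal upper bounds}\label{sec:focal}

In this section, we reduce Theorem \ref{thm:main} to the existence of the following object.

\begin{definition}\label{def:system}
An \emph{encoding system} consists of a Harrison tree $U$, an infinite array $G$ over $(U,\prec)$, and a set $S\subseteq T$ such that:
\begin{enumerate}
\item[(a)] $r\oplus S\oplus G$ is low and hyperarithmetic in $\cO^r$.
\item[(b)] $G^{\succeq v}\in[S]_v$ for every $v\in U$.
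\item[(c)] If $z\in[S]_v$, $v\preceq d$ and $d^-\in W$, then $z_d=G_d$.
\item[(d)] If $z\in[S]_v$, $v^-\notin W$ and $y=r\oplus S\oplus z^{\succ v}$ is low, then $z_v\not\le_h y$.
\end{enumerate}
\end{definition}

The family to be bounded consists of $r$, $S$ and the arrays $G^{\succeq v}$ for $v\notin W$. A low upper bound cannot tell where $W$ ends, so it also has a branch in $[S]_v$ for some $v\in W$. Clause (c) lets us choose this branch to agree with $G$ outside $W$, and clause (d) lets us discard its first column.

\begin{theorem}\label{thm:focal}
If $(U,G,S)$ is an encoding system, then the reals $a_n=r\oplus S\oplus G^{\succeq b\restricts n}$ satisfy the conclusion of Theorem \ref{thm:main}.
\end{theorem}
\begin{proof}
Let $w=r\oplus S\oplus G$. We have $r\le_T a_n\le_T a_{n+1}\le_T w$, and $w<_h\cO^r$ by (a) and Proposition \ref{prop:spector}. Applying (d) to $v=b\restricts(n+1)$ and $z=G^{\succeq v}$ shows that $a_{n+1}\not\le_h a_n$.

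Let $x$ be an upper bound of the $a_n$. If $x$ is not low, then $\cO^r\le_h x$, and we may take $y=w$. So suppose that $x$ is low. Note that $S\le_h x$, and that $G^{\succeq d}\le_h x$ for every $d\notin W$ by Lemma \ref{lem:harrison}(1).

We first find an interval on which the branches in $\HYP(x)$ agree. Let
\[
X=\{d^-\mid \exists v\preceq d\ \exists z,z'\le_h x\ (z\in[S]_v\land z'\in[S]_d\land z_d\ne z'_d)\}.
\]
This set is $\Pi^1_1(x)$ by Proposition \ref{prop:bounded}, and it is disjoint from $W$ by (c). By Lemma \ref{lem:harrison}(4), there is $\sigma\subset b$ strictly below every element of $X$. Now let
\[
Y=\{v\mid v\succ\sigma\}\cup\{v\preceq\sigma\mid \exists z\le_h x\ (z\in[S]_v\land z^{\succeq\sigma}=G^{\succeq\sigma})\}.
\]
Since $G^{\succeq\sigma}\le_h x$, this set is also $\Pi^1_1(x)$. It contains $U\setminus W$ by (b). By Lemma \ref{lem:harrison}(2) and (3), there is $v\in W\cap Y$ with $\sigma\subseteq v^-\subset b$. Fix $z\le_h x$ witnessing $v\in Y$.

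We claim that $z_d=G_d$ for every $d\notin W$. For $d\succeq\sigma$, this holds by the choice of $z$. Otherwise $v\prec d\prec\sigma$. Then $d$ properly extends $\sigma$, since a node to the left of $\sigma$ is also to the left of $v$. Hence $d^-\preceq\sigma$, and so $d^-\notin X$. Comparing $z$ with $z'=G^{\succeq d}$ gives $z_d=G_d$.

Let $y=r\oplus S\oplus z^{\succ v}$. By the claim, $a_n\le_T y$ for every $n$. Also $y\le_h x$, so $y$ is low. As $v^-\notin W$, clause (d) gives $z_v\not\le_h y$. But $z_v\le_h x$, so $y<_h x$.
\end{proof}

\section{Tagged trees with certificates}\label{sec:forcing}

In this section, we prove a theorem of $\ZFC$ that will yield an encoding system when applied in an ill-founded model. Clause (d) concerns branches that need not belong to that model, so the theorem must provide local evidence that can be checked along any branch.

Throughout the section, $(D,\prec)$ is a non-empty countable linear order and $e$ is a function from $D$ to the countable ordinals. Informally, $e(d)$ is the complexity at which the column $G_d$ becomes visible from $S$.

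\subsection{Formulas and certificates}

We use infinitary propositional formulas to describe a set $S\subseteq T$ and an infinite array $z$. The \emph{literals} are
\[
t\in\dot S,\qquad t\notin\dot S,\qquad \dot z_d(i)=j,\qquad \dot z_d(i)\ne j,
\]
where $t\in T$, $d\in D$ and $i,j<\omega$. They have rank $0$. If $\Psi$ is a countable set of formulas, then $\neg\bigvee\Psi$ is a formula, whose rank is the least non-zero ordinal above the ranks of the members of $\Psi$. All other connectives are abbreviations. We write $\rk\varphi$ for the rank of $\varphi$, and $\col\varphi$ for the set of $d$ such that $\dot z_d$ occurs in $\varphi$.

A literal is \emph{refuted} by the opposite literal, and $\neg\bigvee\Psi$ is \emph{refuted} by each member of $\Psi$. We say that $\psi$ \emph{settles} $\varphi$ if $\psi=\varphi$ or $\psi$ refutes $\varphi$. A \emph{fragment} is a countable set of formulas containing every formula that refutes one of its members. The next lemma is the usual one about Hintikka sets.

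\begin{lemma}\label{lem:hintikka}
Let $\Delta$ be a fragment and $\Gamma\subseteq\Delta$. Suppose that every member of $\Delta$ is settled by a member of $\Gamma$, that no member of $\Gamma$ refutes another, and that the literals in $\Gamma$ are true of $(S,z)$. Then $\Gamma$ is the set of members of $\Delta$ that are true of $(S,z)$.
\end{lemma}
\begin{proof}
A member of $\Delta$ is in $\Gamma$ if and only if no member of $\Gamma$ refutes it. This gives the conclusion for literals, and the rest follows by induction on rank.
\end{proof}

\begin{definition}
A \emph{requirement} is a pair $R=(v,\langle\varphi_i\mid i<\omega\rangle)$ such that $v\in D$ and, for every $i$, $\rk\varphi_i<e(v)$ and $\col\varphi_i\subseteq\{d\mid d\succ v\}$. Put
\[
\chi_R=\bigwedge_i\Bigl(\varphi_i\leftrightarrow\bigvee_j\dot z_v(i)=2j\Bigr),\qquad \theta_R=\neg\bigvee\{\chi_R\}.
\]
The \emph{level} of $R$ is $\lev R=\rk\theta_R+1$.
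\end{definition}

Thus $\theta_R$ says that the $\varphi_i$ do not define the parities of the entries of $z_v$. Fix a countable set $\cR$ of requirements. For each $R\in\cR$, fix an enumeration $\langle\eta^R_k\mid k<\omega\rangle$ of the least fragment containing $\theta_R$, with $\eta^R_0=\theta_R$. The formulas in this fragment have rank less than $\lev R$, and mention only columns $d\succeq v$.

A certificate evaluates these formulas one at a time along the branches of $T_v$. Each step also sets a deadline for the next step.

\begin{definition}
Let $R=(v,\langle\varphi_i\rangle)\in\cR$. Let $\lambda$ be a partial function on $T_v$ whose values are pairs $\lambda(s)=(\psi_s,m_s)$, where $\psi_s$ is a formula and $m_s>|s|$ is an integer. The nodes in $\dom\lambda$ are \emph{labeled}, and $\psi_s$ is \emph{asserted} at $s$. The root of $T_v$ is a \emph{checkpoint}. If $s$ is a labeled checkpoint, then every extension of $s$ of length $m_s$ is a \emph{checkpoint}.

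We call $\lambda$ a \emph{certificate} for $R$ if every labeled node $s$ is a checkpoint and, where $s_0\subset\cdots\subset s_k=s$ are the checkpoints along $s$:
\begin{enumerate}
\item $\psi_{s_0}=\theta_R$, and $\psi_{s_i}$ settles $\eta^R_i$ for all $i\le k$.
\item None of $\psi_{s_0},\dots,\psi_{s_k}$ refutes another.
\item No $\dot z$-literal among $\psi_{s_0},\dots,\psi_{s_k}$ is contradicted by an entry of $s$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:cert}
Let $\lambda$ be a certificate for $R=(v,\langle\varphi_i\rangle)$ whose asserted $\dot S$-literals are true of $S$. If every checkpoint along a branch $z$ of $T_v$ is labeled, then $\theta_R$ is true of $(S,z)$.
\end{lemma}
\begin{proof}
There are infinitely many checkpoints along $z$. Let $\Gamma$ be the set of formulas asserted at them. A $\dot z$-literal in $\Gamma$ is consistent with arbitrarily long initial segments of $z$, so it is true. Now apply Lemma \ref{lem:hintikka}.
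\end{proof}

We can now state the main result of this section. The symbol $\infty$ is greater than every ordinal, and we call $h(s)$ the \emph{tag} of $s$.

\begin{theorem}\label{thm:forcing}
There are an infinite array $G$ over $D$, a set $S\subseteq T$ closed under initial segments, a function $h$ on $S$, and certificates $\lambda^R$ for $R\in\cR$, such that:
\begin{enumerate}
\item The initial segments of the arrays $G^{\succeq v}$ are in $S$ and have tag $\infty$. Every other node of $S$ has an ordinal tag, less than the tag of its parent.
\item If $s\in S$ has a column $s_d\not\subseteq G_d$, then $h(s)<\omega\cdot(e(d)+1)$.
\item The $\dot S$-literals asserted by $\lambda^R$ are true of $S$, and every checkpoint $s\in S$ of $\lambda^R$ with $h(s)\ge\omega\cdot\lev R$ is labeled.
\end{enumerate}
\end{theorem}

The statement looks circular, since the certificates constrain $S$ and also make assertions about $S$. The way out is that $\lambda^R$ constrains only nodes whose tags are too large for $\theta_R$ to distinguish.

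\subsection{The forcing}

\begin{definition}
A \emph{condition} is a triple $p=(G_p,h_p,\langle\lambda^R_p\mid R\in\cR\rangle)$ with the following properties.
\begin{enumerate}
\item[(P1)] $G_p$ is a finite array over $D$, of length $|p|$. The initial segments of the arrays $G_p^{\succeq v}$ are the \emph{main nodes} of $p$.
\item[(P2)] $\dom h_p$ is a set of nodes of length at most $|p|$ that is closed under initial segments and contains the main nodes. Some integer bounds all entries of all these nodes. The main nodes have tag $\infty$, and every other node of $\dom h_p$ has an ordinal tag, less than the tag of its parent.
\item[(P3)] If $s\in\dom h_p$ has a column $s_d\not\subseteq(G_p)_d$, then $h_p(s)<\omega\cdot(e(d)+1)$.
\item[(P4)] Each $\lambda^R_p$ is a certificate for $R$ with domain contained in $\dom h_p$, and $p$ verifies the $\dot S$-literals that it asserts. We call $R$ \emph{active} in $p$ if $\lambda^R_p\ne\varnothing$. Only finitely many requirements are active.
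\item[(P5)] If $R$ is active, then every checkpoint $s\in\dom h_p$ of $\lambda^R_p$ that is not a main node and has $h_p(s)\ge\omega\cdot\lev R$ is labeled.
\end{enumerate}
Here $p$ \emph{verifies} $t\in\dot S$ if $h_p(t)>0$, and it verifies $t\notin\dot S$ if $h_p(s)=0$ for some $s\subseteq t$. It verifies a literal about $\dot z_d(i)$ if $i<|p|$ and the literal is true of $G_p$.
\end{definition}

The domain of $h_p$ may be infinite. By (P3), the conditions form a set. The \emph{trivial condition} has length $0$ and no active requirements.

\begin{definition}
For conditions $p,q$ and an ordinal $\gamma$, we write $q\le_\gamma p$ if:
\begin{enumerate}
\item[(E1)] $\dom h_p\subseteq\dom h_q$, and $\min(h_q(s),\omega\cdot\gamma)=\min(h_p(s),\omega\cdot\gamma)$ for all $s\in\dom h_p$.
\item[(E2)] If $\lev R<\gamma$, then $\lambda^R_p\subseteq\lambda^R_q$. If moreover $R$ is active in $q$ but not in $p$, then the deadline set by $\lambda^R_q$ at the root is greater than $|p|$.
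\end{enumerate}
For $C\subseteq D$, we write $q\le^C_\gamma p$ if in addition $(G_p)_d\subseteq(G_q)_d$ for all $d\in C$. We write $q\le p$ if $q\le^D_\gamma p$ for every $\gamma$.
\end{definition}

Note that $q\le_\gamma p$ implies $|q|\ge|p|$. It follows that all these relations are transitive. They are also reflexive, and they become stronger as $\gamma$ and $C$ increase.

\begin{definition}\label{def:force}
We define the following notions simultaneously.
\begin{enumerate}
\item A formula is \emph{valid} if every condition forces it.
\item $p$ is \emph{sound below $\gamma$} if for every active $R$ with $\lev R<\gamma$, the formula $\theta_R$ is valid and $p$ forces every formula asserted by $\lambda^R_p$ at a main node.
\item $p$ is \emph{closed below $\gamma$} if for every active $R$ with $\lev R<\gamma$, every main node that is a checkpoint of $\lambda^R_p$ is labeled.
\item $\PP_\gamma$ is the set of conditions that are sound and closed below $\gamma$.
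\item If $\varphi$ is a literal, then $p\Vdash\varphi$ means that $p$ verifies $\varphi$. If $\varphi=\neg\bigvee\Psi$ has rank $\rho$, then $p\Vdash\varphi$ means that no $q\in\PP_{\rho+1}$ with $q\le^{\col\varphi}_{\rho+1}p$ forces a member of $\Psi$.
\end{enumerate}
A condition is \emph{sound}, or \emph{closed}, if it is so below every ordinal.
\end{definition}

This is a recursion on rank. Indeed, membership in $\PP_{\rho+1}$ involves only requirements of level at most $\rho$, and hence the forcing of formulas of rank less than $\rho$.

\begin{lemma}\label{lem:basic}
Suppose that $\rk\varphi<\gamma$ and $p\Vdash\varphi$.
\begin{enumerate}
\item If $q\le^{\col\varphi}_\gamma p$, then $q\Vdash\varphi$.
\item If $p\in\PP_\gamma$, then $p$ forces no formula that refutes $\varphi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\varphi$ is a literal. Then (1) holds because $\gamma\ge1$, so that (E1) preserves whether a tag is $0$. Clause (2) holds because the initial segments of a node with a positive tag have positive tags. For other formulas, (1) follows from transitivity, and (2) follows by taking $q=p$ in Definition \ref{def:force}(5).
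\end{proof}

\subsection{Retagging}

A condition $q\le_{\gamma+1}p$ may have abandoned the array of $p$. The next lemma returns to that array while keeping everything that $q$ says about tags below $\omega\cdot\gamma$.

\begin{lemma}\label{lem:retag}
Let $p,q\in\PP_{\gamma+1}$, where $p$ is sound and $q\le_{\gamma+1}p$. Let $E\subseteq D$ be a finite set containing every $d$ with $(G_p)_d\not\subseteq(G_q)_d$, and suppose that $e(d)\ge\gamma$ for all $d\in E$. Then for every sufficiently large integer $K$ there is a sound $p^*\le p$ of length $|q|$ such that:
\begin{enumerate}
\item $p^*\le^{D\setminus E}_\gamma q$.
\item $(G_{p^*})_d(i)=K$ whenever $d\in E$ and $|p|\le i<|q|$.
\item $\lambda^R_{p^*}=\lambda^R_p$ whenever $\lev R>\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K$ exceed all entries of the nodes in $\dom h_q$. Let $G_{p^*}$ agree with $G_q$ on the columns outside $E$. For $d\in E$, let its $d$-th column be $(G_p)_d$ followed by copies of $K$. Then $G_{p^*}$ extends $G_p$. In particular, a node of length at most $|p|$ is main for $p^*$ if and only if it is main for $p$. A longer main node of $p^*$ that has a column in $E$ contains the entry $K$. Therefore:
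\begin{itemize}
\item[$(*)$] If $s\in\dom h_q\setminus\dom h_p$ is main for $p^*$, then $s$ has no column in $E$, and $s$ is main for $q$.
\end{itemize}

Let $\dom h_{p^*}$ consist of $\dom h_q$ and the main nodes of $p^*$. Put
\[
h_{p^*}(s)=\begin{cases}
\infty&\text{if $s$ is main for $p^*$,}\\
h_p(s)&\text{if $s\in\dom h_p$,}\\
\min\bigl(h_q(s),\ \omega\cdot\gamma+(|q|-|s|)\bigr)&\text{otherwise.}
\end{cases}
\]
The first two cases agree where they overlap. Call the nodes in the third case \emph{capped}. Their tags are less than $\omega\cdot(\gamma+1)$. Finally, let $\lambda^R_{p^*}$ be $\lambda^R_q$ if $\lev R\le\gamma$, and $\lambda^R_p$ otherwise.

Clauses (2) and (3) are immediate, as are the clauses defining $p^*\le p$. For (1), we need $h_{p^*}$ and $h_q$ to agree up to $\omega\cdot\gamma$ on $\dom h_q$. This holds on $\dom h_p$ because $q\le_{\gamma+1}p$, on capped nodes by definition, and on the remaining nodes by $(*)$. It remains to check that $p^*$ is a sound condition.

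\emph{Property (P2).} Only the decrease of tags needs proof, and only for a capped node $t$ whose parent $s$ is not main for $p^*$. Suppose first that $h_{p^*}(s)=h_q(s)$. This tag is an ordinal, so $t$ is not main for $q$, and $h_{p^*}(t)\le h_q(t)<h_q(s)$. Suppose next that $h_{p^*}(s)\ne h_q(s)$. If $s\in\dom h_p$, then $h_{p^*}(s)\ge\omega\cdot(\gamma+1)$ by (E1). Otherwise $h_{p^*}(s)=\omega\cdot\gamma+(|q|-|s|)$. In both cases $h_{p^*}(t)<h_{p^*}(s)$.

\emph{Property (P3).} For $s\in\dom h_p$ this is inherited from $p$. Let $s$ be capped, with $s_d\not\subseteq(G_{p^*})_d$. If $d\in E$, then $h_{p^*}(s)<\omega\cdot(\gamma+1)\le\omega\cdot(e(d)+1)$. If $d\notin E$, then $s_d\not\subseteq(G_q)_d$, so $h_{p^*}(s)\le h_q(s)<\omega\cdot(e(d)+1)$.

\emph{Property (P4).} The $\dot S$-literals verified by $p$ remain verified. If any certificate is taken from $q$, then $\gamma\ge1$, so those verified by $q$ remain verified too.

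\emph{Property (P5).} Let $R$ be active in $p^*$. Let $s$ be a checkpoint of $\lambda^R_{p^*}$ that is not main for $p^*$, with $h_{p^*}(s)\ge\omega\cdot\lev R$. If $\lev R>\gamma$, then $s$ is not capped. So $s\in\dom h_p$, and $s$ is labeled by (P5) for $p$. If $\lev R\le\gamma$, then $h_q(s)\ge\omega\cdot\lev R$. So $s$ is labeled, either by (P5) for $q$ or because $q$ is closed below $\gamma+1$.

\emph{Soundness.} If $R$ is active in $p^*$, then $\theta_R$ is valid by the soundness assumptions on $p$ and $q$. Let $\lambda^R_{p^*}$ assert $\psi$ at a main node $s$ of $p^*$. If $\lev R>\gamma$, then $s$ is main for $p$ and $p\Vdash\psi$, so $p^*\Vdash\psi$ by Lemma \ref{lem:basic}(1). If $\lev R\le\gamma$, there are three cases.
\begin{itemize}
\item Suppose that $s\in\dom h_p$ and $R$ is not active in $p$. By (E2), $s$ is the root. So $\psi$ is the valid formula $\theta_R$.
\item Suppose that $s\in\dom h_p$ and $R$ is active in $p$. Then $s$ is main for $p$. Since $p$ is closed below $\gamma+1$ and $\lambda^R_p\subseteq\lambda^R_q$, induction along $s$ shows that every checkpoint of $\lambda^R_q$ along $s$ is already labeled by $\lambda^R_p$. Hence $p\Vdash\psi$, and so $p^*\Vdash\psi$.
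\item Suppose that $s\notin\dom h_p$. By $(*)$, $s$ is main for $q$, so $q\Vdash\psi$. Every column mentioned in $\psi$ is a column of $s$, so $\col\psi\cap E=\varnothing$. Also $\rk\psi<\lev R\le\gamma$. Hence $p^*\Vdash\psi$ by (1) and Lemma \ref{lem:basic}(1). \qedhere
\end{itemize}
\end{proof}

The condition $p^*$ need not be closed. Closing it requires settling formulas, which in turn requires retagging. The next lemma shows that this process terminates. Call $q$ a \emph{$\delta$-extension} of $p$ if $q$ is sound, $q\le p$, and $\lambda^R_q=\lambda^R_p$ whenever $\lev R\ge\delta$. This relation is transitive, and becomes weaker as $\delta$ increases.

\begin{lemma}\label{lem:dense}
Let $p$ be sound and let $\delta$ be an ordinal.
\begin{enumerate}
\item $p$ has a $\delta$-extension that is closed below $\delta$.
\item If $\rk\varphi<\delta$, then $p$ has a $\delta$-extension that forces a formula settling $\varphi$.
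\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on $\delta$, for all $p$ at once.

(1) We may assume that some active requirement has level less than $\delta$. Let $\ell<\delta$ be the largest such level. For each active $R$ of level $\ell$, let $k(R)$ be the number of main nodes labeled by $\lambda^R_p$. Apply (2) for $\ell$ finitely many times, and then (1) for $\ell$. We obtain an $\ell$-extension $q\in\PP_\ell$ of $p$ that forces, for each such $R$, a formula $\psi^R$ settling $\eta^R_{k(R)}$.

The certificates of level $\ell$ have not changed, and neither have their labeled main nodes. Each of them has at most one unlabeled checkpoint that is main for $q$. If $\lambda^R_q$ has such a checkpoint $s$, give it the label $(\psi^R,|q|+1)$. All formulas now asserted along $s$ have rank less than $\ell$ and are forced by $q$. So none refutes another, by Lemma \ref{lem:basic}(2), and the literals among them are verified by $q$. Thus we still have a certificate, and (P4) holds. No new checkpoint lies in $\dom h_q$, so (P5) holds as well.

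The resulting condition is $\le q$, and it is sound by Lemma \ref{lem:basic}(1). It is closed below $\ell+1$, and no active requirement has level strictly between $\ell$ and $\delta$. Hence it is as required.

(2) Suppose first that $\varphi$ is a literal. We may append zero rows to $G_p$ and give the new main nodes tag $\infty$. This suffices for $\dot z$-literals. For a literal about $t\in T$, we may thus assume that $|t|\le|p|$. If neither $t\in\dot S$ nor $t\notin\dot S$ is verified, give tag $0$ to the shortest initial segment of $t$ outside $\dom h_p$. Its parent has a positive tag, so the result is a condition. No certificate has changed, and soundness is preserved by Lemma \ref{lem:basic}(1).

Now let $\varphi=\neg\bigvee\Psi$ have rank $\rho$. By (1), we may assume that $p\in\PP_{\rho+1}$. If $p\nVdash\varphi$, there are $\psi\in\Psi$ and $q\in\PP_{\rho+1}$ such that $q\le^{\col\varphi}_{\rho+1}p$ and $q\Vdash\psi$. The set $E=\{d\mid (G_p)_d\not\subseteq(G_q)_d\}$ is disjoint from $\col\varphi$, and it is finite because rows have finite support. For $d\in E$, applying (E1) and (P3) to the node $s=G_p^{\succeq d}$ gives
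\[
\omega\cdot(\rho+1)\le h_q(s)<\omega\cdot(e(d)+1).
\]
So Lemma \ref{lem:retag} applies with $\gamma=\rho$. It gives a $(\rho+1)$-extension $p^*$ of $p$ with $p^*\le^{\col\varphi}_\rho q$. Since $\rk\psi<\rho$, we have $p^*\Vdash\psi$.
\end{proof}

Taking $\delta$ above the levels of all requirements in $\cR$, we see that every sound condition has a sound and closed extension.

\begin{lemma}\label{lem:sat}
Any finitely many formulas forced by a sound condition are simultaneously true of some pair $(S,z)$.
\end{lemma}
\begin{proof}
Let $\Delta$ be a fragment containing the given formulas and all literals. By Lemma \ref{lem:dense}, there are sound and closed conditions $p_0\ge p_1\ge\cdots$ below the given one such that every member of $\Delta$ is settled by a formula forced by some $p_k$. Let $z=\bigcup_k G_{p_k}$, and let $S$ be the set of nodes with a positive tag in some $p_k$. Every literal verified by some $p_k$ is true of $(S,z)$. Let $\Gamma$ be the set of members of $\Delta$ forced by some $p_k$. By Lemma \ref{lem:basic}, no member of $\Gamma$ refutes another. So Lemma \ref{lem:hintikka} applies.
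\end{proof}

\begin{lemma}\label{lem:valid}
For every $R\in\cR$, the formula $\theta_R$ is valid.
\end{lemma}
\begin{proof}
Let $R=(v,\langle\varphi_i\rangle)$ and $\rho=\rk\theta_R$. If $\theta_R$ is not valid, then some $p'\in\PP_{\rho+1}$ forces $\chi_R$. Let $p$ be obtained from $p'$ by emptying the certificates of level greater than $\rho$. Then $p\le^D_{\rho+1}p'$. By Lemma \ref{lem:basic}(1), $p$ is sound and forces $\chi_R$. It is also closed.

Let $i=|p|$. By Lemma \ref{lem:dense}, there is a sound and closed $q\le p$ with $|q|>i$ that forces a formula $\psi$ settling $\varphi_i$. Apply Lemma \ref{lem:retag} with $\gamma=e(v)$ and $E=\{v\}$, choosing $K$ odd if $\psi=\varphi_i$, and even otherwise. We have $\rk\psi<e(v)$ and $v\notin\col\psi$. So the resulting sound condition $p^*$ forces all of
\[
\chi_R,\qquad \psi,\qquad \dot z_v(i)=K.
\]
By the choice of $K$, these formulas cannot be true simultaneously. This contradicts Lemma \ref{lem:sat}.
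\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forcing}]
If $R$ is not active in a sound condition $p$, we can activate it by giving the root the label $(\theta_R,|p|+1)$. The result is a condition below $p$, and it is sound by Lemma \ref{lem:valid}. Starting from the trivial condition and using Lemma \ref{lem:dense}, we can therefore choose sound and closed conditions $p_0\ge p_1\ge\cdots$ of unbounded length such that every $R\in\cR$ is eventually active.

Let $G$, $h$ and $\lambda^R$ be the unions of the corresponding components. Let $S=\{s\mid h(s)>0\}$, and restrict $h$ to $S$. Clauses (1) and (2) follow from (P2) and (P3). Each $\lambda^R$ is a certificate, and its $\dot S$-literals are true by (P4). Finally, let $s\in S$ be a checkpoint of $\lambda^R$ with $h(s)\ge\omega\cdot\lev R$. For large $k$, the requirement $R$ is active in $p_k$, and $s\in\dom h_{p_k}$ is a checkpoint of $\lambda^R_{p_k}$. So $s$ is labeled, either by (P5) or because $p_k$ is closed.
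\end{proof}

\section{Encoding systems exist}\label{sec:exist}

In this section, we apply Theorem \ref{thm:forcing} in an ill-founded model. Together with Theorem \ref{thm:focal}, the following result proves Theorem \ref{thm:main}.

\begin{theorem}
There is an encoding system.
\end{theorem}
\begin{proof}
Fix a finite fragment of $\ZFC$ that proves Theorem \ref{thm:forcing} and the elementary facts about ordinals and relative constructibility used below. By reflection, it has a countable $\omega$-model containing $r$. By Proposition \ref{prop:gandy}, it has such a model $N$ with a code $w\le_T\cO^r$ for which $r\oplus w$ is low. Every real of $N$ is arithmetic in $w$. We identify the well-founded part of $N$ with a transitive set, and call its elements \emph{standard}. Every $r$-recursive well-order has an order type in $N$, so all elements of $L_{\omega_1^r}[r]$ are standard elements of $N$.

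The set of indices of $r$-recursive trees that are well-founded in $N$ is arithmetic in $w$, and it contains the indices of all well-founded ones. Since $\cO^r\not\le_h r\oplus w$, some ill-founded $r$-recursive tree $U$ is well-founded in $N$. In $N$, let $\pi$ be the isomorphism of $(U,\prec)$ with a countable ordinal $\kappa$. Then $\kappa$ is non-standard, and $\pi$ maps the well-founded part $W$ onto the standard ordinals. So $W$ has order type at least $\omega_1^r$. Its proper initial segments are $r$-recursive, so its order type is exactly $\omega_1^r$. Thus $U$ is a Harrison tree.

Working in $N$, let $D=U$ and $e(d)=\pi(d^-)$, and let $\cR$ be the set of requirements that belong to $L_\kappa[r]$. Let $G$, $S$, $h$ and $\langle\lambda^R\mid R\in\cR\rangle$ be given by Theorem \ref{thm:forcing} in $N$. We check Definition \ref{def:system} for $(U,G,S)$. Clauses (a) and (b) are immediate.

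Let $z\in[S]_v$, where $z$ need not belong to $N$. If an initial segment of $z$ had a standard ordinal as its tag, then by Theorem \ref{thm:forcing}(1) the later tags would form an infinite descending sequence of standard ordinals. Hence:
\begin{itemize}
\item[$(\dagger)$] Every tag along $z$ is greater than every standard ordinal.
\end{itemize}

For (c), let $v\preceq d$ and $d^-\in W$. Then $\omega\cdot(e(d)+1)$ is standard. So $z_d=G_d$ by $(\dagger)$ and Theorem \ref{thm:forcing}(2).

For (d), suppose that $v^-\notin W$, that $y=r\oplus S\oplus z^{\succ v}$ is low, and that $z_v\le_h y$. Apply Proposition \ref{prop:borel} to $\{i\mid z_v(i)\text{ is even}\}$. Each bit of $y$ is either determined by $r$ or expressed by a literal about $\dot S$ or about a column $d\succ v$. So recursion on the Borel codes, carried out in the admissible set $L_{\omega_1^r}[r]$, gives a sequence $\langle\varphi_i\mid i<\omega\rangle\in L_{\omega_1^r}[r]$ of formulas that mention only columns $d\succ v$ and satisfy
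\[
\varphi_i\text{ is true of }(S,z)\iff z_v(i)\text{ is even}.
\]
The ranks of these formulas are standard, while $e(v)$ is not. Hence $R=(v,\langle\varphi_i\rangle)$ belongs to $\cR$, and $\chi_R$ is true of $(S,z)$.

The formula $\theta_R$ and the ordinal $\lev R$ are standard. Since $N$ is an $\omega$-model, its enumeration of the fragment generated by $\theta_R$ really enumerates that fragment, and $\lambda^R$ really is a certificate with respect to it. By $(\dagger)$ and Theorem \ref{thm:forcing}(3), every checkpoint of $\lambda^R$ along $z$ is labeled. Lemma \ref{lem:cert} makes no use of $e$, so we may apply it outside $N$. It shows that $\theta_R$ is true of $(S,z)$. This is a contradiction, because $\theta_R$ is the negation of $\chi_R$.
\end{proof}

\section{Upper bounds for \texorpdfstring{$\beta$}{beta}-models}

In this section, we deduce Theorem \ref{thm:beta} from Theorem \ref{thm:main}. Let $\cO^{(n)}$ be the $n$-th iterate of the hyperjump, starting from $\varnothing$, and let $\cO^{(\omega)}=\bigoplus_n\cO^{(n)}$. The minimum $\beta$-model of $\PCA$, which is also the model used to bound the rank of this theory in \cite[\S8]{JLPW}, is
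\[
M_0=\{x\mid \exists n\ x\le_T\cO^{(n)}\}.
\]
The following fact is well known.

\begin{lemma}\label{lem:omega}
If $x$ is an upper bound of $M_0$, then $\cO^{(\omega)}\le_h x$.
\end{lemma}
\begin{proof}
The graph of the hyperjump is $\Pi^1_1$. Hence the relation $z=\langle\cO^{(0)},\dots,\cO^{(n)}\rangle$ is $\Pi^1_1$ in $z$ and $n$. For each $n$, its unique solution lies in $\HYP(x)$. By Proposition \ref{prop:bounded}, both $\cO^{(\omega)}$ and its complement are $\Pi^1_1(x)$.
\end{proof}

We now encode a counterexample into Cohen reals over $M_0$, in such a way that $\cO^{(\omega)}$ can decode it.

\begin{proof}[Proof of Theorem \ref{thm:beta}]
Let $a_0,a_1,\ldots\in2^\omega$ be given by Theorem \ref{thm:main} for $r=\cO^{(\omega)}$. There is a list, arithmetic in $r$, of the dense open subsets of the finite powers of $2^{<\omega}$ that belong to $M_0$. Define a tree embedding $F\colon2^{<\omega}\to2^{<\omega}$, arithmetic in $r$, level by level. At level $m$, choose the $2^m$ values to be pairwise incomparable, and extend them so that every tuple of distinct values lies in those of the first $m$ dense sets that have the matching arity. We also write $F$ for the induced injection on $2^\omega$. Then any finitely many distinct reals in the range of $F$ are mutually Cohen generic over $M_0$.

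Put
\[
g_n=\cO^{(n)}\oplus F(a_0)\oplus\cdots\oplus F(a_n),\qquad M=\bigcup_n\HYP(g_n).
\]
We have $g_n\le_T g_{n+1}$, and Proposition \ref{prop:cohen} gives
\[
\omega_1^{g_n}=\omega_1^{\cO^{(n)}}<\omega_1^{\cO^{(n+1)}}\le\omega_1^{g_{n+1}}.
\]
So $\cO^{g_n}\le_h g_{n+1}$ by Proposition \ref{prop:spector}. Thus $M$ is a countable Turing ideal closed under the hyperjump, and such an ideal is a $\beta$-model of $\PCA$ \cite[\S VII.1]{Simpson}.

Since $g_n\le_h a_n$, every upper bound of $\{a_n\mid n<\omega\}$ is an upper bound of $M$. Conversely, let $x$ be an upper bound of $M$. Then $r\le_h x$ by Lemma \ref{lem:omega}, so $a_n\le_h r\oplus F(a_n)\le_h x$ for every $n$. Hence $M$ and $\{a_n\mid n<\omega\}$ have the same upper bounds, and none of these is minimal.
\end{proof}

\end{document}
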